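\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{claim}{Claim}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\Qb{\overline{\mathbb Q}}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\PSL{\mathrm{PSL}}
\def\Ad{\operatorname{Ad}}\def\tr{\operatorname{tr}}\def\inj{\operatorname{inj}}
\def\dist{\operatorname{dist}}\def\pr{\operatorname{pr}}\def\Lip{\mathrm{Lip}}
\def\cC{\mathcal C}\def\cR{\mathcal R}\def\cO{\mathcal O}\def\cE{\mathcal E}
\def\mm{\mathfrak m}\def\sfs{\mathsf s}\def\vare{\varepsilon}

\begin{document}
\title{Effective equidistribution without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

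\begin{abstract}
We prove effective equidistribution of expanding translates of unipotent orbits for every reducible lattice in $\SL_2(\R)\times\SL_2(\R)$, with periodic orbits as the only obstruction. The rate is polynomial for all lattices with algebraic entries and for almost all lattices. For an arbitrary lattice it is $\exp(-c(\log T)^{1/D})$ with an explicit $D$.

The proof combines a Margulis function and a multislicing theorem with a closing lemma that is stable under deformation of the lattice.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Ratner \cite{Ra}, an ergodic joining of the horocycle flows on two hyperbolic surfaces of finite area is either the product or comes from a common finite cover. This holds for every pair of surfaces, as does the corresponding equidistribution theorem for expanding translates \cite{Sh}. Neither result gives a rate.

Lindenstrauss, Mohammadi and Wang \cite{LMW1,LMW2} obtained a polynomial rate for \emph{arithmetic} lattices in $\SL_2(\C)$ and $\SL_2(\R)\times\SL_2(\R)$. Later work, such as \cite{LMWY,LMY}, treats other groups but keeps this hypothesis. For lattices with algebraic entries, \cite[Thm.~1.3]{LMW2} gives a weaker dichotomy. The obstruction there is a nearby $\SL_2(\R)$-orbit with Zariski dense stabilizer, and such an orbit need not be periodic. In $\SL_2(\C)$, where all lattices have algebraic entries, Solan \cite{So} proved that the stabilizers of non-periodic orbits have critical exponent bounded away from $1$. He also announced that this removes the extra obstruction.

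Irreducible lattices in $\SL_2(\R)\times\SL_2(\R)$ are arithmetic. What remains are the reducible lattices, which are the subject of this paper. They vary in continuous families, so most of them do not have algebraic entries. For those we know of no earlier rate valid for every starting point.

\medskip
Let $H=\SL_2(\R)$, embedded diagonally in $G=H\times H$, and put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
u^-_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
Let $\Gamma<G$ be a reducible lattice, so that it contains a product $\Gamma_1\times\Gamma_2$ with finite index. Let $X=G/\Gamma$, with its invariant probability measure $m_X$ and the metric induced by a right invariant Riemannian metric. Write $\|\varphi\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant, and
\[
\mathsf{Err}(x_0,T)=\sup_{\|\varphi\|_\Lip\le1}\Bigl|\int_0^1\varphi(a_{\log T}u_rx_0)\,dr-\int\varphi\,dm_X\Bigr|.
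\]
Let $d$ be the transcendence degree of the field generated by the traces of $\Gamma_1\cup\Gamma_2$. Then $d=0$ exactly when $\Gamma$ has algebraic entries. Put
\[
D=1\ \text{ if } d=0,\qquad D=d+2\ \text{ if } d>0.
\]

\begin{thm}\label{main}
Let $\Gamma$ be any reducible lattice. There are $A,\kappa>0$, depending only on $X$, with the following property. For every $x_0\in X$, every $R\ge A\inj(x_0)^{-A}$ and every $T\ge\exp(A(\log R)^D)$, at least one of the following holds.
\begin{enumerate}
\item $\mathsf{Err}(x_0,T)\le R^{-\kappa}$.
\item There is $x\in X$ such that $Hx$ is periodic, $\operatorname{vol}(Hx)\le R$, and $\dist(x,x_0)\le R^AT^{-1}$.
\end{enumerate}
\end{thm}

When $d=0$ the condition on $T$ is $T\ge R^A$, and applying the theorem with $R^{1/A}$ covers all $T\geq R$. We thus obtain the conclusion of \cite[Thm.~1.1]{LMW1} without arithmeticity, and without the factor $(\log T)^A$ present in part (2) of \cite[Thm.~1.1]{LMW2}. When $d>0$ only the range of $T$ changes. Taking $x_0=a_{-\log T}x$ gives an effective form of Ratner's disjointness theorem.

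\begin{cor}
Suppose $\Gamma_1,\Gamma_2$ are cocompact and no conjugate of $\Gamma_2$ is commensurable with $\Gamma_1$. There is $c>0$ such that for all $x\in X$ and $T\ge2$,
\[
\Bigl|\frac1T\int_0^T\varphi(u_rx)\,dr-\int\varphi\,dm_X\Bigr|\ll\|\varphi\|_\Lip\exp\bigl(-c(\log T)^{1/D}\bigr).
\]
\end{cor}

With transcendental entries the rate is still polynomial outside very small exceptional sets.

\begin{thm}\label{generic}
Let $\Gamma_1,\Gamma_2$ be any lattices in $H$.
\begin{enumerate}
\item There is $\cE\subset H$ of Hausdorff dimension zero with the following property. If $x_0=(g_1\Gamma_1,g_2\Gamma_2)$ and $g_1^{-1}g_2\notin\cE$, then $\mathsf{Err}(x_0,T)\ll_{x_0}T^{-\kappa}$ for some $\kappa=\kappa(x_0)>0$.
\item Suppose $\Gamma_1$ is torsion free, and let $\Gamma_1^s$ be obtained from it by a twist of length $s$ along a fixed simple closed geodesic. For all $s$ outside a set of Hausdorff dimension zero, there is $\kappa>0$ such that
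\[
\mathsf{Err}(x_0,T)\ll_s\inj(x_0)^{-1}T^{-\kappa}\qquad\text{for all }x_0\in G/(\Gamma_1^s\times\Gamma_2).
\]
\end{enumerate}
\end{thm}

By Fubini's theorem in Fenchel--Nielsen coordinates, the bound in (2) holds for every $\Gamma_2$ and almost every point of any Teichm\"uller space of positive dimension. We also obtain the analogue of Solan's gap theorem.

\begin{thm}\label{gap}
For any lattices $\Gamma_1,\Gamma_2<H$ there is $\vare>0$ such that, for every $g\in H$, the group $\Gamma_1\cap g\Gamma_2g^{-1}$ is a lattice or has critical exponent at most $1-\vare$.
\end{thm}

The constants in Theorems \ref{main} and \ref{gap} come from a compactness argument and are not explicit. The following statement, which we believe to be true, is \emph{not} proved here.

\begin{conj}
Theorem \ref{main} holds with $D=1$ for every reducible lattice.
\end{conj}

The only loss in our argument is the elimination step in \S\ref{sec:closing}. A similar obstacle occurs for random walks, see the discussion in \cite[\S1.1]{BH}.

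\medskip
Sections \ref{sec:high}--\ref{sec:improve} reduce equidistribution to a count of near coincidences between $\Gamma_1$ and a conjugate of $\Gamma_2$. They follow the three phases of \cite{LMW2,BH}, applied to the fibres of the projection to the second factor. The dimension increment is that of B\'enard and He \cite{BH}.

The main new step is in \S\S\ref{sec:rigid}--\ref{sec:closing}. Many near coincidences become exact after a small algebraic deformation of the lattices, and we show that the exact coincidences then come from a periodic orbit of the original pair. Using other places of the trace field for such a purpose goes back to Margulis' superrigidity, and to \cite{MM,BFMS,So}. The combination of an almost law with the product formula is borrowed from Chen, Hurtado and Lee \cite{CHL}.

\section{Some preliminaries}\label{sec:prelim}

All statements may be proved on a finite cover. We therefore assume that $\Gamma=\Gamma_1\times\Gamma_2$ with $\Gamma_i$ torsion free. Put $X_i=H/\Gamma_i$, with invariant probability measure $m_i$. The norm $\|\cdot\|$ on matrices is the operator norm, $|\cdot|$ denotes Haar or Lebesgue measure, and $\inj$ is truncated at a small constant. Implied constants may depend on $X$.

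There is $0<\kappa_0<1$ such that, for functions $\varphi,\psi$ on $X_i$ of Lipschitz norm at most $1$ with $\int\varphi\,dm_i=0$,
\begin{equation}\label{mix}
\Bigl|\int\varphi(hz)\psi(z)\,dm_i\Bigr|\ll\|h\|^{-\kappa_0},\qquad
\Bigl|\int_0^1\varphi(a_tu_rz)\,dr\Bigr|\ll\frac{e^{-\kappa_0t}}{\inj(z)};
\end{equation}
see \cite{KM}. Since $a_{t-s}u_{r'}a_su_r=a_tu_{r+e^{-s}r'}$, for $|\Phi|\le1$, $0<c\le1$ and $s\geq0$ we have
\begin{equation}\label{split}
\int_0^1\Phi(a_tu_r)\,dr=\int_0^1\frac1c\int_0^c\Phi(a_{t-s}u_{r'}a_su_r)\,dr'\,dr+O(e^{-s}).
\end{equation}

The group $\Gamma_i$ has $\ll\rho^2$ elements of norm at most $\rho$, and a cyclic subgroup has $\ll\rho$ of them. Centralizers of nontrivial elements are cyclic. If $a,b\in\Gamma_i$ do not commute, then they have no common eigenline, and $|\tr[a,b]-2|\gg1$ by discreteness. In that case $1,a,b,ab$ is a basis of $\mathrm M_2(\R)$, with determinant $\pm(\tr[a,b]-2)$.

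For $g\in\GL_2(\R)$, $\rho\ge1$ and $\delta\ge0$ define
\begin{align*}
\Lambda(g)&=\{(\gamma_1,\gamma_2)\in\Gamma:\gamma_1=g\gamma_2g^{-1}\},\\
\cC(g,\rho,\delta)&=\{(\gamma_1,\gamma_2)\in\Gamma:\|\gamma_1\|\le\rho,\ \|\gamma_1-g\gamma_2g^{-1}\|\le\delta\}.
\end{align*}
Suppose that $\rho$ is large, $g\in H$, $\|g\|\le\rho^{1/10}$ and $\delta\le\rho^{-2}$. By discreteness, both projections $\pr_i$ are injective on $\cC=\cC(g,\rho,\delta)$. Also $\|\gamma_2\|\le2\rho\|g\|^2$ on $\cC$. Hence, if $\#\cC>\rho^{19/10}$, then $\pr_2\cC$ contains two noncommuting elements.

\begin{lemma}\label{linear}
Let $g,g'$ have determinant $\pm1$, and let $\rho^5\delta$ be small. Suppose $\cC(g,\rho,\delta)\cap\cC(g',\rho,\delta)$ contains two pairs whose second coordinates do not commute. Then $g'g^{-1}=\pm1+O(\rho^5\delta)$.
\end{lemma}

\begin{proof}
Let $a,b$ be the conjugates by $g$ of these second coordinates. They have norm $\ll\rho$, and conjugation by $g'g^{-1}$ moves each of $1,a,b,ab$ by $O(\rho\delta)$. By Cramer's rule it moves every matrix of norm one by $O(\rho^5\delta)$.
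\end{proof}

\section{From large dimension to equidistribution}\label{sec:high}

For a finite measure $\nu$ on $X_1$, let $\Delta(\nu;b,\alpha)$ be the infimum of the mass of $\nu-\nu'$ over all measures $\nu'\le\nu$ that give every ball of radius $b$ mass at most $b^\alpha$. Call $\varphi:X\to\R$ \emph{balanced} if $\|\varphi\|_\Lip\le1$ and $\int\varphi(z,y)\,dm_1(z)=0$ for all $y\in X_2$. Put $\theta=\kappa_0/8$.

\begin{prop}\label{high}
Let $0<b<1$ and $e^\ell=b^{-1/2}$. For every probability measure $\nu$ on $X_1$, every $y\in X_2$ and every balanced $\varphi$,
\[
\Bigl|\iint_0^1\varphi(a_\ell u_r(z,y))\,dr\,d\nu(z)\Bigr|\ll b^\theta+\Delta(\nu;b,3-\theta)+\nu\{\inj<b\}.
\]
\end{prop}

\begin{proof}
Let $F(z)$ be the inner integral. Its Lipschitz constant is $\ll b^{-1/2}$, and by \eqref{mix},
\[
\|F\|_{L^2(m_1)}^2\ll\int_0^1\!\!\int_0^1(1+e^\ell|r-r'|)^{-\kappa_0}\,dr\,dr'\ll b^{4\theta}.
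\]
Suppose $\nu'\le\nu$ is supported on $\{\inj\ge b\}$ and gives balls of radius $b$ mass at most $b^{3-\theta}$. Comparing $|F|$ with its averages over these balls gives $\int|F|\,d\nu'\ll b^{1/2}+b^{-\theta}\|F\|_{L^1}\ll b^\theta$.
\end{proof}

\section{Inheritance of separation}\label{sec:sep}

We use a Margulis function for the diagonal of $X_1\times X_1$, in the manner of \cite{EM}. For $w\in\mathfrak{sl}_2(\R)$, the upper right entry of $\Ad(u_r)w$ is a polynomial in $r$ of degree at most two, whose largest coefficient is $\asymp\|w\|$. Therefore
\begin{equation}\label{quad}
\bigl|\{r\in[0,1]:\|\Ad(a_tu_r)w\|\le\vare e^t\|w\|\}\bigr|\ll\vare^{1/2}.
\end{equation}
In particular, $\int_0^1\|\Ad(a_tu_r)w\|^{-1/3}dr\ll e^{-t/3}\|w\|^{-1/3}$.

\begin{lemma}\label{marg}
There is $c>0$ such that for all $z\ne z'$ in $X_1$ and all $t\ge0$,
\begin{align*}
\int_0^1\inj(a_tu_rz)^{-1/3}dr&\ll e^{-ct}\inj(z)^{-1/3}+1,\\
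\int_0^1\dist(a_tu_rz,a_tu_rz')^{-1/3}dr&\ll e^{-ct}\bigl(\dist(z,z')^{-1/3}+\inj(z)^{-1/3}\bigr)+1.
\end{align*}
\end{lemma}

\begin{proof}
Let $h=a_\ell u_r$, where $e^\ell$ is a large integer. If $\inj(z)$ is small enough in terms of $\ell$, then $z$ and $hz$ lie in a cusp. In that case $\inj(hz)\asymp\|\Ad(h)w\|$, where $\exp w$ is the shortest nontrivial element fixing $z$. Otherwise $\inj(hz)\gg_\ell1$.

Next, either $\dist(hz,hz')\gg e^{-\ell}\inj(z)$, or the shortest displacement from $hz$ to $hz'$ is the conjugate by $h$ of the shortest displacement $\exp w$ from $z$ to $z'$. In the second case $\dist(hz,hz')\asymp\|\Ad(h)w\|$ and $\|w\|\asymp\dist(z,z')$.

By \eqref{quad}, both $F=\inj(z)^{-1/3}$ and $F=\dist(z,z')^{-1/3}+e^\ell\inj(z)^{-1/3}$ therefore satisfy
\[
\int_0^1F(a_\ell u_r\,\cdot)\,dr\le Ce^{-\ell/3}F+C_\ell,
\]
with $C$ independent of $\ell$. Put $I(t)=\int_0^1F(a_tu_r\,\cdot)\,dr$. For $t\in\ell\mathbb N$, cut $[0,1]$ into $e^t$ equal intervals. Since $u_r$, $r\in[0,1]$, changes $F$ by a bounded factor, we get $I(t+\ell)\le C'e^{-\ell/3}I(t)+C_\ell$. Fix $\ell$ large and iterate.
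\end{proof}

\begin{prop}\label{sep}
There is $A_1\geq1$ with the following property. Let $0<\eta,\delta<1/2$, $\inj(z)\ge\eta$, $\dist(z,z')\ge\delta$, and $t\ge\log\frac1\delta+A_1\log\frac1\eta$. Then for all $b>0$,
\begin{align*}
|\{r\in[0,1]:\inj(a_tu_rz)\le b\}|&\ll b^{1/3},\\
|\{r\in[0,1]:\dist(a_tu_rz,a_tu_rz')\le b\}|&\ll b^{1/3}+\eta^{1/3}.
\end{align*}
\end{prop}

\begin{proof}
The first bound follows from Lemma \ref{marg}, and so does the second if $\dist(z,z')\ge\eta^4$. Otherwise we may assume $\eta$ is small, and write $z'=\exp(w)z$ with $\|w\|\asymp\dist(z,z')$. Define $s$ by $e^s\|w\|=\eta^3$. Then $s\le\log\frac1\delta$ and $e^{-s}\ll\eta$. By Lemma \ref{marg} and \eqref{quad}, outside a set of $r$ of measure $\ll\eta^{1/3}$,
\[
\inj(a_su_rz)\ge\eta^2\qquad\text{and}\qquad\eta^4\le\|\Ad(a_su_r)w\|\ll\eta^3.
\]
For such $r$ we have $\dist(a_su_rz,a_su_rz')\gg\eta^4$. Apply Lemma \ref{marg} to this pair for the remaining time $t-s$, and use \eqref{split}.
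\end{proof}

\section{Improving the dimension}\label{sec:improve}

The following is \cite[Thm.~1.6]{BH}, at scale $b^2$ and after conjugation by the Weyl element. A \emph{$b$-box} is a set $\{u_v^-a_tu_x:|v|\le\frac12,\ t\in I,\ x\in J\}$, where $I,J\subset[-\frac12,\frac12]$ are intervals of lengths $b$ and $b^2$.

\begin{thm}[B\'enard--He]\label{BH}
For every $\kappa>0$ there is $\vare_0>0$ such that the following holds for small $b$ and all $\alpha\in[\kappa,3-\kappa]$. Let $\vartheta$ be a probability measure on $\mathrm{SO}(2)$ and $\nu$ a measure on the unit ball of $H$. Assume that balls of radius $s\in[b^2,b^{\vare_0}]$ have $\vartheta$-measure at most $s^\kappa$ and $\nu$-measure at most $s^\alpha$. Then for all $k$ outside a set of $\vartheta$-measure at most $b^{\vare_0}$, there is $A_k\subset H$ with $\nu(H\setminus A_k)\le b^{\vare_0}$ and
\[
\nu(A_k\cap k\mathsf Q)\le b^{\alpha+\vare_0}\qquad\text{for every $b$-box $\mathsf Q$.}
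\]
\end{thm}

Fix $\kappa=\min(\theta,1/6)$ and $\vare_1=\vare_0/10$.

\begin{lemma}\label{incr}
Let $\alpha\in[\kappa,3-\kappa]$, let $b$ be small, and put $e^\tau=b^{-1+2\vare_1}$. Let $\nu$ be a measure of mass at most $1$ on $\{\inj\ge b^{\vare_1}\}\subset X_1$, giving balls of radius $s\in[b^2,b^{\vare_1}]$ mass $\ll s^\alpha$. Then
\[
\int_0^{1/10}\Delta(a_\tau u_r\nu;b,\alpha+\vare_1)\,dr\ll b^{\vare_1}.
\]
\end{lemma}

\begin{proof}
Cut $\nu$ into $\ll b^{-6\vare_1}$ pieces, each carried by a ball of radius $b^{2\vare_1}$ about a point $z_j$ with $\inj(z_j)\ge b^{\vare_1}$. Lift the pieces to $H$ by $g\mapsto gz_j$. Write $u_r=pk^{-1}$, with $p$ lower triangular and $k$ a rotation of angle $\arctan r$. Then $a_\tau pa_{-\tau}$ is bounded. Apply Theorem \ref{BH} to the law of $k$ and to a constant multiple of each piece. On average over $r$, the total mass discarded is $\ll b^{\vare_0-6\vare_1}$.

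Suppose $a_\tau u_rgz_j$ and $a_\tau u_rg'z_j$ lie in one ball of radius $b$. Then $k^{-1}g'z_j=nk^{-1}gz_j$, where
\[
n=u^-_{O(b^{2\vare_1})}\,a_{O(b)}\,u_{O(b^{2-2\vare_1})}.
\]
By injectivity, $k^{-1}g'=nk^{-1}g$. In the coordinates $u_v^-a_tu_x$, left multiplication by $n$ changes $t$ by $O(b)$ and $x$ by $O(b^{2-2\vare_1})$. So, in each piece, the preimage of the ball is covered by $\ll b^{-2\vare_1}$ sets $k\mathsf Q$. The mass that remains in the ball is $\ll b^{\alpha+\vare_0-8\vare_1}=b^{\alpha+2\vare_1}$.
\end{proof}

\begin{prop}\label{fibre}
There are $A_2,c>0$ with the following property. Let $0<\eta,\delta<1/2$, let $\sigma$ be a probability measure on $\{\inj\ge\eta\}\subset X_1$, and put $\pi=\sigma\otimes\sigma\{\dist<\delta\}$. For $t\ge\log\frac1\delta+A_2\log\frac1\eta$, $y\in X_2$ and balanced $\varphi$,
\[
\Bigl|\iint_0^1\varphi(a_tu_r(z,y))\,dr\,d\sigma(z)\Bigr|\ll(\eta+\pi)^c.
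\]
\end{prop}

\begin{proof}
We may assume that $\zeta=\eta+\pi$ is small. Let $P(\alpha)$ be the statement that, for some $0<c\le1$ and $A\ge A_1$ depending only on $X$ and $\alpha$,
\[
\int_0^1\Delta(a_tu_r\sigma;b,\alpha)\,dr\ll b^c\qquad\text{if }\zeta^c\le b\le1\text{ and }t\ge\log\tfrac1\delta+A\log\tfrac1\eta.
\]
To prove $P(1/6)$, put $\nu=a_tu_r\sigma$ and discard the points $z$ with $\nu(B(z,2b))>b^{1/6}$. Their mass is at most $b^{-1/6}\nu\otimes\nu\{\dist<2b\}$. By Proposition \ref{sep}, its average over $r$ is $\ll b^{-1/6}(b^{1/3}+\eta^{1/3}+\pi)\ll b^{1/6}$ for $b\ge\zeta$.

Suppose $P(\alpha)$ holds, with $\alpha\in[\kappa,3-\kappa]$. Let $b^2\ge\zeta^c$ and $t\ge\log\frac1\delta+(A+1)\log\frac1\eta$, and take $\tau$ from Lemma \ref{incr}. Apply $P(\alpha)$ at time $t-\tau$ at every dyadic scale in $[b^2,2b^{\vare_1}]$. Take the minimum of the resulting measures and restrict it to $\{\inj\ge b^{\vare_1}\}$. This gives a measure $\nu_r\le a_{t-\tau}u_r\sigma$ satisfying the hypothesis of Lemma \ref{incr}. The average loss of mass is $\ll b^{c\vare_1}+b^{\vare_1/3}$. Lemma \ref{incr} and \eqref{split} now give $P(\alpha+\vare_1)$.

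After boundedly many steps we reach $P(3-\theta)$. Put $b=\zeta^c$ and $e^\ell=b^{-1/2}$. Apply Proposition \ref{high} to the measure $a_{t-\ell}u_r\sigma$ and the point $a_{t-\ell}u_ry$. Integrate over $r$, using Proposition \ref{sep} and \eqref{split}.
\end{proof}

\begin{prop}\label{crit}
For every $0<\vare\le1/10$ there are $A_3,c>0$ such that the following holds for large $\rho$. Let $\|g_1\|,\|g_2\|\le\rho^{\vare/40}$, $g=g_1^{-1}g_2$ and $0<\delta\le\rho^{-2}$. If $\#\cC(g,\rho,\delta)\le\rho^{2-\vare}$, then $x_0=(g_1\Gamma_1,g_2\Gamma_2)$ satisfies
\[
\mathsf{Err}(x_0,T)\le\rho^{-c}\qquad\text{for all }T\ge\rho^{A_3}/\delta.
\]
\end{prop}

\begin{proof}
Functions of the second coordinate alone are handled by \eqref{mix}, so it suffices to treat balanced $\varphi$. Put $\beta=\rho^{-\vare/40}$, $e^s=\rho\beta^3$, $t=\log T-s$, and
\[
E=\{u_v^-a_{s+\tau}u_{r'}:v,\tau\in[0,\beta],\ r'\in[0,1]\}.
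\]
Then $|E|\asymp\rho\beta^5$, and $\|hg_1\|\le\frac12\rho^{1/2}$ for $h\in E$. For $r\in[0,1]$ we have $u_ru_v^-a_\tau=pu_{O(1)}$, where $p=1+O(\beta)$ is lower triangular. Integrating first over $r'$, we obtain
\begin{equation}\label{thick}
\int_0^1\varphi(a_{\log T}u_rx_0)\,dr=\frac1{|E|}\int_E\int_0^1\varphi(a_tu_rhx_0)\,dr\,dh+O(\beta).
\end{equation}
The law of $hx_0$ is $\int_{X_2}\sigma_y\otimes\delta_y\,dy$, where $dy$ is induced by Haar measure on $H$ and
\[
\sigma_y=|E|^{-1}\sum_{h\in E,\ hg_2\Gamma_2=y}\delta_{hg_1\Gamma_1}.
\]
Each $\sigma_y$ is supported on $\{\inj\ge\rho^{-2}\}$. Put $\delta'=\delta\rho^{-3}$ and $\Pi_y=\sigma_y\otimes\sigma_y\{\dist<\delta'\}$.

Suppose $h,h'\in E$ contribute to $\Pi_y$. Then $h'g_2=hg_2\gamma_2$ and $h'g_1=nhg_1\gamma_1$, with $\gamma_i\in\Gamma_i$ and $n=1+O(\delta')$. With $q=hg_1$, this gives
\[
g\gamma_2g^{-1}=q^{-1}nq\gamma_1,\qquad\|q\|,\|q\gamma_1\|\le\rho^{1/2}.
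\]
Hence $(\gamma_1,\gamma_2)\in\cC=\cC(g,\rho,\delta)$. For given $\gamma_1$, the set of such $q$ has measure $\ll\rho/\|\gamma_1\|$. Indeed, this bounds the area of the intersection of two hyperbolic discs of radius $\log\rho$ whose centres are $2\log\|\gamma_1\|$ apart. Splitting the sum at $\|\gamma_1\|=\rho^{1-\vare/2}$, we get
\[
\int\Pi_y\,dy\ll|E|^{-2}\sum_{\cC}\frac{\rho}{\|\gamma_1\|}\ll|E|^{-2}\rho^{2-\vare/2}\ll\rho^{-\vare/4}.
\]
Let $M_y$ be the mass of $\sigma_y$, and put $\pi_y=\Pi_y/M_y^2$ when $M_y>0$. Then $\int M_y\,dy=1$ and $\int\pi_yM_y\,dy\le\int\Pi_y^{1/2}dy\ll\rho^{-\vare/8}$. Apply Proposition \ref{fibre} to $\sigma_y/M_y$, with $\eta=\rho^{-2}$ and with $\delta'$ in place of $\delta$. Integrating against $M_y\,dy$ and using Jensen's inequality bounds \eqref{thick} by a negative power of $\rho$.
\end{proof}

\section{Large subgroups and rigidity}\label{sec:rigid}

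Let $\lambda_0(\Lambda)$ be the bottom of the Laplace spectrum on the surface defined by a subgroup $\Lambda<\Gamma_i$. Probability measures $p_n$ on $\Gamma_i$-sets are \emph{asymptotically invariant} if $\|\gamma p_n-p_n\|_1\to0$ for each $\gamma\in\Gamma_i$.

\begin{lemma}\label{large}
\textup{(a)} For every $\lambda>0$ there is $c>0$ such that each $\Lambda<\Gamma_i$ with $\lambda_0(\Lambda)\ge\lambda$ has $\ll_\lambda\rho^{2-c}$ elements of norm at most $\rho$.

\textup{(b)} If $\lambda_0(\Lambda_n)\to0$, then the sets $\Gamma_i/\Lambda_n$ carry asymptotically invariant probability measures.
\end{lemma}

\begin{proof}
Let $V$ be a small neighbourhood of $1$ in $H$.

(a) By the decay of spherical functions, averaging over $\{\|h\|\le2\rho\}$ has norm $\ll\rho^{-c}$ on $L^2(H/\Lambda)$. Its matrix coefficient at the indicator of $V\Lambda$ is $\gg\rho^{-2}\#\{\gamma\in\Lambda:\|\gamma\|\le\rho\}$.

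(b) There are unit vectors $f_n\in L^2(H/\Lambda_n)$ with $\|hf_n-f_n\|_2\to0$ locally uniformly in $h$. Put $F_n=|f_n|^2$ and $p_n(z)=\int_VF_n(hz)\,dh$ for $z\in\Gamma_i/\Lambda_n$. The square root of the pushforward of $F_n$ to $X_i$ is also almost invariant. By the spectral gap of $X_i$ it tends to a constant, so $\sum_zp_n(z)\gg1$. Moreover,
\begin{align*}
\sum_z|p_n(\gamma z)-p_n(z)|&\le\frac1{|V|}\sum_z\int_V\int_V|F_n(h\gamma z)-F_n(h'z)|\,dh\,dh'\\
&\le\frac1{|V|}\int_{V\gamma V^{-1}}\|F_n(k\,\cdot)-F_n\|_1\,dk\longrightarrow0.
\end{align*}
Now normalize $p_n$.
\end{proof}

Let $\Gamma_i''$ be the second derived subgroup of $\Gamma_i$. Choose noncommuting $a,b\in\Gamma_i''$ with $a$ hyperbolic, and conjugate $\Gamma_i$ so that $a$ is diagonal and $|b_{12}|=1$. The entries of $a$ and $b$ are then algebraic over $\Q(\tr\Gamma_i'')$. Using the basis $1,a,b,ab$ and the trace form, so are the entries of all elements of $\Gamma_i''$. The same follows for $\Gamma_i$, because $\gamma\in\Gamma_i$ is determined up to sign by $\gamma a\gamma^{-1}$ and $\gamma b\gamma^{-1}$.

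Let $\cR\subset\R$ be the ring generated by the entries of $\Gamma_1\cup\Gamma_2$. It is finitely generated and has transcendence degree $d$. A \emph{specialization} is a ring homomorphism $\cR\to\Qb\cap\R$.

Suppose specializations $\sfs_n$ converge pointwise to the inclusion, and write $x^{(n)}=\sfs_n(x)$. They preserve parabolic traces. So for large $n$ they map $\Gamma_i$ isomorphically onto lattices $\Gamma_i^{(n)}$, which converge to $\Gamma_i$ in Teichm\"uller space. In particular, uniformly in large $n$:
\begin{itemize}
\item a bound on $\|\gamma^{(n)}\|$ confines $\gamma$ to a finite set;
\item points of $H/\Gamma_i^{(n)}$ with small injectivity radius lie in cusps;
\item for each $\eta>0$, the points with $\inj\ge\eta$ have bounded representatives in $H$.
\end{itemize}

\begin{prop}\label{rigid}
Let $\sfs_n$ be as above, let $g_n\in\GL_2(\Qb\cap\R)$, and put
\[
\Lambda_n=\{(\gamma_1,\gamma_2)\in\Gamma:\gamma_1^{(n)}g_n=g_n\gamma_2^{(n)}\}.
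\]
Assume that for $i=1,2$ the sets $\Gamma_i/\pr_i\Lambda_n$ carry asymptotically invariant probability measures. Then, along a subsequence, $\Lambda_n=\Lambda(g_n^*)$ for some $g_n^*\in\GL_2(\R)$. Moreover, either the indices $[\Gamma_1:\pr_1\Lambda_n]$ are bounded along this subsequence, or $\Gamma_1$ and $\Gamma_2$ are both arithmetic.
\end{prop}

\begin{proof}
We may assume $g_n\in H$, after rescaling, passing to a subsequence and, if necessary, conjugating $\Gamma_2$ by $\operatorname{diag}(1,-1)$. Fix a nonprincipal ultrafilter $\omega$. Limits in $n$, and the phrase ``almost all $n$'', refer to $\omega$.

Let $Z_n\cong\Gamma_1/\pr_1\Lambda_n$ be the orbit of $g_n\Gamma_2^{(n)}$ in $H/\Gamma_2^{(n)}$ under $\Gamma_1^{(n)}$, with the given measure $p_n$. Then $\mm(B)=\lim p_n(B\cap Z_n)$ is a finitely additive $\Gamma_1$-invariant probability measure on $Z=\bigsqcup Z_n$. For $z\in Z_n$ choose a representative $g_z\in H$ of least norm, and define $\alpha(\gamma,z)\in\Gamma_2$ by
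\begin{equation}\label{cocycle}
\gamma^{(n)}g_z=g_{\gamma z}\,\alpha(\gamma,z)^{(n)}.
\end{equation}
For $\psi:Z\to\R$ put $\mm_\psi(B)=\lim_{M\to\infty}\mm(B\cap\{\psi>M\})$, and call $\psi$ \emph{tight} if $\mm_\psi=0$. If $|\psi(\gamma z)-\psi(z)|$ is bounded outside sets of arbitrarily small $\mm$-measure, then $\mm_\psi$ is $\gamma$-invariant.

\subsubsection*{Step 1: no escape of mass}
Let $\psi=-\log\inj$. When $\psi(z)$ is large, the short elements fixing $z$ determine a line $[w_z]\in\mathbb P(\mathfrak{sl}_2(\R))$. When $\psi(z)$ is large in terms of $\gamma$, we have $[w_{\gamma z}]=\Ad(\gamma^{(n)})[w_z]$. So $\mm_\psi$ pushes forward to a finite $\Gamma_1$-invariant Borel measure on this projective space. By Furstenberg's lemma, an unbounded strongly irreducible group preserves no such nonzero measure. Thus $\psi$ is tight.

It follows that $\|g_z\|$ is tight. By \eqref{cocycle}, for each $\gamma$ the element $\alpha(\gamma,z)$ lies in a finite set, outside a set of arbitrarily small $\mm$-measure. Therefore
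\[
\mu(f)=\int f(g_z\Gamma_2)\,d\mm(z),\qquad f\in C_c(X_2),
\]
defines a $\Gamma_1$-invariant probability measure on $X_2$. By Benoist--Quint \cite[Thm.~1.1]{BQ}, a nonatomic probability measure on $X_2$ invariant under a finitely generated Zariski dense subgroup of $H$ equals $m_2$. So either $\mu$ has an atom or $\mu=m_2$.

\subsubsection*{Step 2: the atomic case}
An atom $x_*=g_*\Gamma_2$ has a finite orbit, so its stabilizer $\Gamma_*=\pr_1\Lambda(g_*)$ has finite index in $\Gamma_1$. The linear equations $\gamma_1\xi=\xi\gamma_2$, for $(\gamma_1,\gamma_2)\in\Lambda(g_*)$, have coefficients in $\cR$ and solution space $\R g_*$. Hence some positive multiple $\xi$ of $g_*$ has entries in $\cR$. Normalizing $\xi^{(n)}$ gives $g_{*,n}\in H$ with $g_{*,n}\to g_*$. The point $x_n=g_{*,n}\Gamma_2^{(n)}$ is fixed by $\Gamma_*$. As $\Gamma_*$ has finitely many cosets, it is the full stabilizer of $x_n$ for large $n$.

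Suppose $x_n\notin Z_n$ for almost all $n$. Then $\psi(z)=-\log\dist(z,x_n)$ is finite, and it is not tight because $\mu\{x_*\}>0$. When $\psi(z)$ is large, write $z=\exp(w_z)x_n$ with $w_z\ne0$ small. For $\gamma\in\Gamma_*$ and $\psi(z)$ large in terms of $\gamma$, we have $w_{\gamma z}=\Ad(\gamma^{(n)})w_z$. This contradicts Furstenberg's lemma, as in Step 1.

So $x_n\in Z_n$ for almost all $n$. Then $\Lambda_n$ is conjugate in $\Gamma$ to $\Lambda(g_*)$, and the proposition holds with bounded index.

The same construction applies with the two factors exchanged. (The two indices are proportional, by comparison of covolumes.) We may therefore assume that \emph{both} constructions give Haar measure.

\subsubsection*{Step 3: the other places}
Let $F_n$ be a number field containing $\sfs_n(\cR)$ and the entries of $g_n$, so that $g_z\in\SL_2(F_n)$ for $z\in Z_n$. For a place $v$ of $F_n$, extend $|\cdot|_v$ to $\Qb$. Let $\|\cdot\|_v$ be the operator norm, taken for the Euclidean norm if $v\mid\infty$ and for the maximum norm otherwise. Fix finite generating sets of $\Gamma_1,\Gamma_2$, and put
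\[
\lambda_v=\max_{\gamma\text{ generator}}\log\|\gamma^{(n)}\|_v+1_{v\mid\infty}.
\]
Choose places $v_n$ with $\lambda_n=\lambda_{v_n}>0$. Let $K$ be the ring of sequences $(x_n)$ in $\Qb$ with $|x|:=\lim|x_n|_{v_n}^{1/\lambda_n}<\infty$, modulo those with $|x|=0$. This is an algebraically closed valued field. If the $v_n$ are archimedean and $\lim\lambda_n<\infty$, then $K=\C$. Otherwise $K$ is nonarchimedean. The maps $\sfs_n$ induce a homomorphism $\tau:\cR\to K$. Matrices over $K$ carry the limit norm, and we put $N(\gamma)=\log\|\tau(\gamma)\|$.

\begin{claim}
Suppose $\tau(w)$ has an eigenvalue $\varsigma$ with $|\varsigma|>1$, for some $w\in\Gamma_i''$. Then $K=\C$, and there is $c\in\GL_2(\C)$ with $\tau(\gamma)=\pm c\gamma c^{-1}$ for all $\gamma\in\Gamma_i$.
\end{claim}

By symmetry take $i=1$. A finite $\tau(\Gamma_1)$-orbit in $\mathbb P^1(K)$ would consist of eigenlines of $\tau(w)$. Then $\tau(\Gamma_1)$ would be metabelian and $\tau(w)=1$. So there is no finite orbit, and $w$ has conjugates $w_1,w_2,w_3$ whose images have distinct contracting lines. Every line stays a definite distance from at least two of these. Hence, for a fixed large $j$ and every nonzero $\xi\in\mathrm M_2(K)$,
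\begin{equation}\label{three}
\sum_{l=1}^3\log\frac{\|\tau(w_l)^j\xi\|}{\|\xi\|}\ge(2-1)j\log|\varsigma|-O(1)\ge2.
\end{equation}

We first show that $\psi(z)=\lambda_n^{-1}\log\|g_z\|_{v_n}$ is tight. By \eqref{cocycle} and Step 1, $\mm_\psi$ is $\Gamma_1$-invariant. Put
\[
f(\gamma,z)=\lambda_n^{-1}\log\bigl(\|\gamma^{(n)}g_z\|_{v_n}/\|g_z\|_{v_n}\bigr),
\]
which is bounded in $z$. By the Cartan decomposition, $g\in\SL_2$ differs from a rank one matrix by a matrix of norm $\|g\|_v^{-1}$. Consequently
\[
\frac{\|\gamma g\alpha\|_v}{\|g\alpha\|_v}=\frac{\|\gamma g\|_v}{\|g\|_v}\Bigl(1+O\bigl(\|\gamma\|_v^2\|\alpha\|_v^2\|g\|_v^{-2}\bigr)\Bigr)
\]
for $\gamma,\alpha\in\SL_2$, once the error term is small. At a finite place the two ratios are equal once $\|g\|_v>\|\gamma\|_v\|\alpha\|_v$. By \eqref{cocycle}, it follows that
\[
f(\gamma\gamma',z)-f(\gamma',z)-f(\gamma,\gamma'z)\to0\qquad\text{as }\psi(z)\to\infty,
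\]
provided $\alpha(\gamma',z)$ stays in a finite set. Thus $\chi(\gamma)=\int f(\gamma,z)\,d\mm_\psi$ is a homomorphism $\Gamma_1\to\R$, and so $\chi(w_l^j)=0$.

On the other hand, for almost all $n$ we have $\sum_lf(w_l^j,z)\ge1$ for all $z\in Z_n$. Otherwise, dividing a sequence of counterexamples $g_z$ by their largest entries would give a matrix $\xi$ violating \eqref{three}. Integrating, we get $\mm_\psi(Z)\le0$, so $\psi$ is tight.

Choose $M$ such that the set where $\|g_z\|>M$ or $\psi(z)>M$ has $\mm$-measure less than $1/20$. For $\gamma\in\Gamma_1$, let $B(\gamma)$ be the compact set of points $g\Gamma_2$ for which there is $\beta\in\Gamma_2$ with
\[
\|g\|\le M,\qquad\|\gamma g\beta^{-1}\|\le M+1,\qquad|N(\beta)-N(\gamma)|\le2M+1.
\]
Take $\beta=\alpha(\gamma,z)$, and read \eqref{cocycle} both in $\R$ and at $v_n$. Since $\mu=m_2$, this gives $m_2(B(\gamma))\ge9/10$.

Suppose $\gamma'=k\gamma k'\in\Gamma_1$, with $k,k'\in H$ of norm at most $C$. Since $m_2$ is $H$-invariant, $B(\gamma')$ meets $k'^{-1}B(\gamma)$. At a common point, the corresponding elements satisfy $\beta'=\beta_0\beta\beta_1$, where $\beta_0,\beta_1\in\Gamma_2$ have norm bounded in terms of $C$ and $M$. Hence $N(\gamma')=N(\gamma)+O_C(1)$. By the Cartan decomposition, this applies whenever $\|\gamma\|$ and $\|\gamma'\|$ have bounded ratio.

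Let $\ell(\gamma)$ and $\ell_\tau(\gamma)$ be the logarithms of the spectral radii of $\gamma$ and $\tau(\gamma)$. Comparing high powers of two hyperbolic elements, we get
\begin{equation}\label{prop}
\ell_\tau=\kappa_\tau\,\ell\quad\text{on }\Gamma_1
\end{equation}
for a constant $\kappa_\tau$. (Both sides vanish on parabolic elements.) Evaluating at $w$ shows $\kappa_\tau>0$.

Take $a,b\in\Gamma_1$ with crossing axes, so that $\ell(ab^{\pm1})<\ell(a)+\ell(b)$. If $K$ were nonarchimedean, \eqref{prop} would give $|\tau(\tr ab^{\pm1})|<|\tau(\tr a\tr b)|$. This contradicts $\tr a\tr b=\tr ab+\tr ab^{-1}$. So $K=\C$.

We finish as in \cite{DK}. The image of $\tau(\Gamma_1)$ in $\PSL_2(\C)$ is unbounded and has no finite orbit. So the identity component $L$ of its real Zariski closure is $\PSL_2(\C)$ or a conjugate of $\PSL_2(\R)$. Let $\Gamma_0$ be the preimage of $L$, a normal subgroup of finite index. The Jordan projections of a Zariski dense subgroup of a semisimple group span a cone with nonempty interior \cite{Be}. By \eqref{prop}, the graph of $\tau|_{\Gamma_0}$ is therefore not Zariski dense in $\PSL_2(\R)\times L$. By Goursat's lemma it lies in the graph of an isomorphism. Hence $\tau$ is projectively a conjugation on $\Gamma_0$. Since $\Gamma_0$ is normal with trivial centralizer, the same holds on $\Gamma_1$. This proves the Claim.

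The sign in the Claim is a character, so it is trivial on $\Gamma_i''$. For each $i$ and each choice of the $v_n$, we conclude that:
\begin{itemize}
\item[(i)] if $K$ is nonarchimedean, then $|\tau(\tr w)|\le1$ for all $w\in\Gamma_i''$;
\item[(ii)] if $K=\C$, then either $\tau(\tr\Gamma_i'')\subset[-2,2]$, or $\tau$ fixes $\tr w$ for all $w\in\Gamma_i''$ and $(\tr\gamma)^2$ for all $\gamma\in\Gamma_i$.
\end{itemize}

\subsubsection*{Step 4: heights}
Let $y$ be an integer polynomial in traces of elements of $\Gamma_1''\cup\Gamma_2''$. There is $C_y$ such that, for every $\vare>0$, for almost all $n$ and all places $v$ of $F_n$,
\begin{equation}\label{local}
\log^+|y^{(n)}|_v\le\vare\lambda_v+C_y1_{v\mid\infty}.
\end{equation}
Indeed, this is clear when $\lambda_v=0$, and any other sequence of exceptional places contradicts (i) or (ii).

Give $v$ the weight $e_v=[F_{n,v}:\Q_v]/[F_n:\Q]$. Let $h$ be the Weil height, and put $h_n=\sum e_v\lambda_v$. There is a finite set $W\subset\Gamma_1''\cup\Gamma_2''$ such that each entry of each generator is a root of a polynomial over $\Z[\tr W]$. The leading coefficients of these polynomials remain nonzero under $\sfs_n$ for large $n$. Hence, by \eqref{local},
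\[
h_n\ll1+\sum_{w\in W}h(\tr w^{(n)})\ll1+\vare h_n.
\]
So $h_n\le h_0$ for some constant $h_0$ and almost all $n$.

We claim that every $t\in\tr\Gamma_i''$ is algebraic. Suppose $t$ is transcendental. Choose $a,b\in\Gamma_i''$ generating a purely hyperbolic free group of rank two. By \cite{Th} there is a nontrivial word $\mathsf w$ with $\|\mathsf w(k,k')-1\|\le1/10$ for all $k,k'\in\mathrm{SU}(2)$. Put $y=2-\tr\mathsf w(a,b)\ne0$. A pair in $\SL_2(\C)$ generating a group with all traces in $[-2,2]$ has the character of a pair in $\mathrm{SU}(2)$. So $|\tau(y)|\le1/100$ in the first case of (ii), for the usual absolute value of $\C$.

Fix $l$ with $2^l>2|y|$. By the pigeonhole principle, for each $m$ there is a nonzero $P\in\Z[x]$ of degree at most $l$, with coefficients bounded by $2^m$, such that $|P(t)|\ll_{l,t}2^{-ml}$. For large $m$, the element $\Xi=y^mP(t)$ is nonzero and satisfies $|\tau(\Xi)|<1/4$ in both cases of (ii).

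Thus for each $M$, for almost all $n$, we have $|\Xi^{(n)}|_v\le1/2$ at every archimedean $v$ with $\lambda_v\le M$. The other archimedean places have total weight at most $h_0/M$. Since $\Xi^{(n)}\to\Xi\ne0$, the product formula and \eqref{local} give
\[
0=\sum_ve_v\log|\Xi^{(n)}|_v\le-\Bigl(1-\frac{h_0}M\Bigr)\log2+\frac{C_\Xi h_0}M+\vare h_0.
\]
This is false for large $M$ and small $\vare$.

Hence $\cR\subset\Qb$. An algebraic number has finitely many conjugates, so $\sfs_n$ is the inclusion for large $n$, and $\Lambda_n=\Lambda(g_n)$.

Finally, apply (i) and (ii) with the $v_n$ induced by one fixed absolute value on $\Qb$. If the traces of $\Gamma_i''$ are bounded at a place, then so is $\Gamma_i''$, as it spans the matrix algebra. Then so is $\Gamma_i$, which normalizes it. Therefore the traces of $\Gamma_i$ are algebraic integers, and they are bounded under every complex embedding that moves some $(\tr\gamma)^2$. These are the conditions of Takeuchi's criterion \cite{Ta}, so $\Gamma_1$ and $\Gamma_2$ are arithmetic.
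\end{proof}

\section{Closing lemma}\label{sec:closing}

\begin{prop}\label{closing}
There are $0<\vare\le1/10$ and $C\geq2$ with the following property. Let $\rho\ge C$, let $g\in H$ with $\|g\|\le\rho^\vare$, and let $0\le\delta\le\exp(-C(\log\rho)^D)$. If $\#\cC(g,\rho,\delta)>\rho^{2-\vare}$, then there is $g_*\in H$ with
\[
[\Gamma_1:\Gamma_1\cap g_*\Gamma_2g_*^{-1}]\le\rho^C\qquad\text{and}\qquad\|g_*g^{-1}-1\|\le\rho^C\delta.
\]
\end{prop}

We use the following consequence of \cite[Thm.~1]{JPT}. Let a subset of $\R^m$, $m\ge2$, be defined by a bounded number of equations and non-strict inequalities, and let $P$ be a further polynomial. Suppose all these polynomials have degree $O(L)$ and integer coefficients of size $e^{O(L)}$. Then the minimum of $P$ on a compact connected component of the set is either zero or at least $\exp(-O(L^{m+1}))$ in absolute value.

\begin{proof}
Suppose not, and take counterexamples with $\vare_n\to0$ and $C_n\to\infty$. We mostly drop the index $n$, and write $L=\log\rho$ and $\cC=\cC(g,\rho,\delta)$. Let $Q\in\cR$ be the determinant of the quadratic form
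\[
\xi\mapsto\sum_{(\gamma_1,\gamma_2)\in\cC}\|\gamma_1\xi-\xi\gamma_2\|_{\mathrm{HS}}^2\qquad\text{on }\mathrm M_2(\R).
\]
Testing the form at $g$ gives $0\le Q\le e^{O(L)}\delta^2$. Every homomorphism $\cR\to\R$ takes a nonnegative value at $Q$.

Include among the generators of $\Gamma_i$ a parabolic generator for each cusp. Follow the geodesic from a base point to its image under $\gamma\in\Gamma_i$. An excursion of length $l$ into a cusp winds $\ll e^{l/2}$ times around it. So if $\|\gamma\|\le\rho^2$, then $\gamma$ is a product of $O(L)$ generators, their inverses, and powers $p^j$ of parabolic generators, with $\sum\log|j|\ll L$. Such a power equals $(\pm1)^j(1+j(\pm p-1))$. It follows that $Q$ is a polynomial in the entries of the generators, of degree $O(L)$, with integer coefficients of size $e^{O(L)}$.

We find specializations $\sfs_n$, converging to the inclusion, with $\sfs_n(Q)=0$. If $d=0$, then $Q$ lies in a fixed number field and has height $O(L)$. Liouville's inequality gives $Q=0$ for large $n$, and we take the inclusion.

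If $d>0$, write the fraction field of $\cR$ as $\Q(t_1,\dots,t_d,t_{d+1})$, with $t_1,\dots,t_d$ algebraically independent. Put $\mathbf t=(t_1,\dots,t_{d+1})$, and let $f$ be the irreducible integer polynomial with $f(\mathbf t)=0$. There is an integer polynomial $q$ with $q(\mathbf t)\neq0$ and $\cR\subset\Z[\mathbf t,1/q(\mathbf t)]$. Real zeros of $f$ near $\mathbf t$ thus define homomorphisms $\cR\to\R$. For some $j\ll L$ we have $q(\mathbf t)^{2j}Q=P(\mathbf t)$, where $P$ has degree $O(L)$ and integer coefficients of size $e^{O(L)}$.

Intersect $\{f=0\}$ with a box containing $\mathbf t$, of side $O(1/\rho)$, whose vertices have denominator $\lceil\rho\rceil$. On this set $P\ge0$, while
\[
P(\mathbf t)\le\exp\bigl(O(L)-2C_nL^{d+2}\bigr).
\]
By the quoted bound with $m=d+1$, the polynomial $P$ vanishes somewhere on the set for large $n$. Its zero set there is defined over $\Q$, so it contains a real algebraic point. This point gives $\sfs_n$.

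In both cases the specialized quadratic form is degenerate. So there is a nonzero matrix $g_n$ over $\Qb\cap\R$ with $\gamma_1^{(n)}g_n=g_n\gamma_2^{(n)}$ on $\cC$. It is invertible, since $\pr_2\cC$ contains two elements whose specializations have no common eigenline.

The group $\Lambda_n$ of Proposition \ref{rigid} contains $\cC$. Each $\pr_i\Lambda_n$ therefore has more than $\rho^{2-\vare_n}$ elements of norm at most $2\rho^{1+2\vare_n}$. By Lemma \ref{large}, the hypothesis of Proposition \ref{rigid} holds. Along a subsequence, we get $\cC\subset\Lambda_n=\Lambda(g_*)$ with $\det g_*=\pm1$. By Lemma \ref{linear}, after changing the sign of $g_*$, we have $g_*g^{-1}=1+O(\rho^5\delta)$. In particular $g_*\in H$.

To reach a contradiction it remains to bound the index by $\rho^{O(1)}$. By Proposition \ref{rigid} we may assume that $\Gamma_1$ and $g_*\Gamma_2g_*^{-1}$ are arithmetic. We use standard facts from \cite[Ch.~8]{MR}. Let $k_1,k_2$ be their invariant trace fields. The subgroups generated by squares span orders $\cO_1,\cO_2$ in their invariant quaternion algebras. They have finite index in the groups $\cO_1^1,\cO_2^1$ of elements of norm one, and these indices do not depend on $g_*$.

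Let $a,b$ be the squares of two noncommuting elements of $\pr_1\cC$, and let $k\subset k_1\cap k_2$ be the trace field of $\langle a,b\rangle$. If $k\ne k_i$, a nontrivial embedding of $k_i$ would fix $k$. The traces of $\langle a,b\rangle$ would then be bounded, which is false. So $k_1=k_2=k$, and both quaternion algebras are spanned by $1,a,b,ab$.

The span $\cO$ of these four elements over the integers of $k$ is an order contained in $\cO_1\cap\cO_2$. Its discriminant $(\tr[a,b]-2)^2$ has norm $\rho^{O(1)}$, because its other conjugates are bounded. So $m=[\cO_1:\cO]\le\rho^{O(1)}$. The group $\cO^1\subset\cO_1^1\cap\cO_2^1$ contains the principal congruence subgroup of level $m$ of $\cO_1^1$, which has index at most $m^{4[k:\Q]}$. The required bound follows.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\vare$ and $C$ from Proposition \ref{closing}, and the corresponding $A_3$ from Proposition \ref{crit}. Put $\rho=R^{1/(2C)}$ and $\delta=\rho^{A_3}/T$. Write $x_0=(g_1\Gamma_1,g_2\Gamma_2)$ with $\|g_i\|\ll\inj(x_0)^{-1/2}$, and put $g=g_1^{-1}g_2$. If $A$ is large, then $\rho$ is large, $\|g_i\|\le\rho^{\vare/40}$, and $\delta\le\exp(-C(\log\rho)^D)$.

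If $\#\cC(g,\rho,\delta)\le\rho^{2-\vare}$, then Proposition \ref{crit} gives (1). Otherwise, take $g_*$ from Proposition \ref{closing} and put $x=(g_1\Gamma_1,g_1g_*\Gamma_2)$. The orbit $Hx$ is periodic, with volume $\ll\rho^C=R^{1/2}$. Since $g_1g_*g_2^{-1}=g_1(g_*g^{-1})g_1^{-1}$, we have $\dist(x,x_0)\ll\rho^{C+1}\delta$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Take $\vare$ from Proposition \ref{closing}. If the critical exponent exceeds $1-\vare/2$, then $\#\cC(g,\rho,0)>\rho^{2-\vare}$ for arbitrarily large $\rho$. That proposition, with $\delta=0$, shows that the intersection has finite index in $\Gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
(1) For an integer $K>5$, let $\cE_K$ be the set of $g$ with $\#\cC(g,\rho,\rho^{-K})>\rho^{19/10}$ for infinitely many dyadic $\rho$. For $g$ in a fixed compact set, there are $\ll\rho^8$ choices of two pairs as in Lemma \ref{linear}. Each choice confines $g$ to two balls of radius $\ll\rho^{5-K}$. So $\dim\cE_K\le8/(K-5)$, and $\cE=\bigcap\cE_K$ has dimension zero. If $g_1^{-1}g_2\notin\cE_K$, apply Proposition \ref{crit} with a dyadic $\rho\asymp T^{1/(A_3+K)}$.

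(2) Let $\mathsf c$ be the geodesic, and restrict $s$ to a compact interval. The norms of $\gamma\in\Gamma_1$ and of its twist $\gamma^s$ are then bounded by fixed powers of each other. Let $l(\cdot)$ denote translation length. Call $\gamma$ \emph{crossing} if its axis crosses a lift of $\mathsf c$.

Wolpert's formula \cite{Wo} expresses $\frac{d^2}{ds^2}l(\gamma^s)$ as a sum of positive terms, indexed by pairs of crossing points. A diagonal term is at least $\frac12\sin^2\phi$, where $\phi$ is the crossing angle. If $a,b$ have axes crossing at angle $\phi$, then
\[
2-\tr[a,b]=4\sinh^2\tfrac{l(a)}2\,\sinh^2\tfrac{l(b)}2\,\sin^2\phi,
\]
and this is at least $4$ in a torsion free Fuchsian group. Hence, for crossing $\gamma$ and some constant $C$,
\[
\frac{d^2}{ds^2}l(\gamma^s)\gg e^{-l(\gamma^s)}\gg\|\gamma\|^{-C}.
\]
For crossing $\gamma_1$ and any $\gamma_2\in\Gamma_2$, put $\varrho=\|\gamma_1\|+\|\gamma_2\|$. The inequality $|l(\gamma_1^s)-l(\gamma_2)|\le\varrho^{-K}$ confines $s$ to two intervals of length $\ll\varrho^{(C-K)/2}$. There are $\ll\rho^4$ pairs with $\varrho\le\rho$. So the set of $s$ satisfying infinitely many of these inequalities has dimension at most $8/(K-C)$.

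Discard the intersection of these sets over $K$, and the countably many $s$ at which two such lengths coincide. Fix any remaining $s$, and rename $\Gamma_1^s$ as $\Gamma_1$. Then for some $K$,
\begin{equation}\label{traces}
|\tr\gamma_1-\tr\gamma_2|\gg(\|\gamma_1\|+\|\gamma_2\|)^{-K}\qquad\text{for all crossing $\gamma_1$ and all $\gamma_2$.}
\end{equation}

Let $\rho$ be large, $\|g\|\le\rho^{1/10}$ and $\cC=\cC(g,\rho,\rho^{-6K-2})$. By \eqref{traces}, no element of $\pr_1\cC$, and no product of two such elements, is crossing. Thus all of these fix vertices in the tree dual to the lifts of $\mathsf c$. By Serre's lemma \cite[I.6.5]{Se}, the set $\pr_1\cC$ has a common fixed vertex.

The vertex stabilizers are finitely generated, have infinite covolume, and form at most two conjugacy classes. So their values of $\lambda_0$ are bounded below. Lemma \ref{large}(a) gives $\#\cC\le\rho^{2-\vare}$ for a fixed $\vare>0$. Proposition \ref{crit} now gives $\mathsf{Err}(x_0,T)\ll T^{-\kappa}$ whenever $\inj(x_0)\ge T^{-\kappa}$, for a small $\kappa>0$. For other $x_0$ the asserted bound is trivial.
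\end{proof}

\begin{thebibliography}{LMWY}
\bibitem[BFMS]{BFMS} U.~Bader, D.~Fisher, N.~Miller, M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).
\bibitem[BH]{BH} T.~B\'enard, W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.
\bibitem[Be]{Be} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).
\bibitem[BQ]{BQ} Y.~Benoist, J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem[CHL]{CHL} L.~Chen, S.~Hurtado, H.~Lee, \emph{A height gap in $\GL_m(\Qb)$ and almost laws}, arXiv preprint (2021).
\bibitem[DK]{DK} F.~Dal'Bo, I.~Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris 330 (2000).
\bibitem[EM]{EM} A.~Eskin, G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.
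\bibitem[JPT]{JPT} G.~Jeronimo, D.~Perrucci, E.~Tsigaridas, \emph{On the minimum of a polynomial function on a basic closed semialgebraic set and applications}, SIAM J. Optim. 23 (2013).
\bibitem[KM]{KM} D.~Kleinbock, G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171 (1996).
\bibitem[LMW1]{LMW1} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang, \emph{Polynomial effective equidistribution}, C. R. Math. 361 (2023), 507--520.
\bibitem[LMW2]{LMW2} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. 204 (2026).
\bibitem[LMWY]{LMWY} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang, L.~Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, preprint (2025).
\bibitem[LMY]{LMY} E.~Lindenstrauss, A.~Mohammadi, L.~Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, arXiv:2601.09983.
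\bibitem[MR]{MR} C.~Maclachlan, A.~Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.
\bibitem[MM]{MM} G.~Margulis, A.~Mohammadi, \emph{Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[Ra]{Ra} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem[Se]{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.
\bibitem[Sh]{Sh} N.~Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).
\bibitem[So]{So} O.~N.~Solan, \emph{Critical exponent gap and leafwise dimension}, arXiv:2404.00700.
\bibitem[Ta]{Ta} K.~Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan 27 (1975).
\bibitem[Th]{Th} A.~Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013).
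\bibitem[Wo]{Wo} S.~Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. 117 (1983).
\end{thebibliography}
\end{document}
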